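\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand\qq{{\mathbb{Q}}}
\newcommand\mt{\mathbin{\overset\bullet\rightsquigarrow}}
\newcommand\pa{\partial}
\newcommand\ad{\operatorname{ad}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\hh{{\mathfrak{h}}}
\newcommand\mm{{\mathfrak{m}}}
\newcommand\st{{\mathfrak{s}}}
\newcommand\grt{{\mathfrak{grt}_1}}
\newcommand\cT{{\mathcal{T}}}

\begin{document}

\title{The normalizer of the Johnson image and the Galois obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, in every degree and for large genus, the Galois obstructions
in the Johnson cokernel are exactly the classes of the symplectic derivations
which normalize the Johnson image, and we represent all of them by a formula
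involving the Bernoulli numbers.
\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

The Johnson homomorphisms embed the graded quotients of the Johnson filtration
of the mapping class group of the surface $\Sigma_{g,1}$ into the Lie algebra
$\hh_g$ of symplectic derivations of a free Lie algebra \cite{Mo1}.
Hain \cite{H1} proved that, for $g\geq3$, their rational image $\mm_g$ is generated
in degree $1$. The cokernel $\hh_g/\mm_g$ is large. Parts of it are detected by
the traces of Morita \cite{Mo1} and Enomoto--Satoh \cite{ES}, and by the Turaev
cobracket \cite{KK}. More recently the Johnson homomorphisms have been studied by
means of graph complexes and embedding calculus \cite{KRW} \cite{FNW} \cite{NW}.\par

Another part of the cokernel has an arithmetic origin. As was predicted by Oda and
proved by Nakamura \cite{N}, Matsumoto \cite{Ma} and Takao \cite{Ta}, the absolute
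Galois group of $\qq$ gives rise to classes in $(\hh_g/\mm_g)\otimes\qq_\ell$,
called the Galois obstructions. Morita \cite{Mo2} posed the problem of describing them.
By their construction they normalize $\mm_g$, and this is a linear
condition with no arithmetic in it. So one is led to ask whether it characterizes them:
\begin{quote}
{\it Is every element of $\hh_g$ which normalizes the Johnson image a Galois
obstruction, modulo the Johnson image?}
\end{quote}
See \cite{MSS1} and \cite{H2} for the background. The first Galois obstruction lies in
degree $6$. Morita, Sakasai and Suzuki determined the structure of $\hh_g$ up to this
degree in \cite{MSS1}, and studied that obstruction in \cite{MSS2}.
We know of no earlier result which bounds the normalizer in arbitrary degree.\par

In this paper we answer the question affirmatively in each degree $k$ for
$g\geq 3k+3$ (Theorem \ref{galois}). We deduce it from a statement which holds for
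all $g\geq2$ and in all degrees (Theorem \ref{main}). Let $\st_g$ consist of the
elements of $\hh_g$ which enter the Johnson image after handles are added. Then the
normalizer of $\st_g$, modulo $\st_g$, is the Grothendieck--Teichm\"uller Lie algebra
$\grt$. We do not decide whether $\st_g=\mm_g$ outside the stable range.
The Deligne--Drinfeld conjecture, now a theorem \cite{O} \cite{W2} \cite{EnS},
is needed only to pass from $\grt$ to the Galois group.\par

The method comes from Kawazumi's computation of the Turaev cobracket in genus $0$
\cite{K}. There tori are glued to the holes of the surface, so that the operation
$\mt$ of Massuyeau and Turaev \cite{MT} induces its genus $0$ counterpart.
The intersection form is then found from the boundary loop alone, and
self-intersections are computed from generators by a product formula.
We use these devices to pass between punctures and handles.
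The role of the self-intersection map is played by a Lie homomorphism $P$,
which describes pushing a puncture along a loop. Replacing the puncture by one foot
of a new handle, we show that the derivations commuting with $P$ form $\st_g$.
For a derivation in the normalizer, we show that the failure to commute with $P$
depends only on the boundary and the puncture, and obeys the pentagon equation.\par

The genus $0$ prototype of our theorem is Ihara's work on derivations of braid Lie
algebras \cite{I}. Grothendieck--Teichm\"uller theories in positive genus, such as
\cite{E} \cite{Fe} \cite{HoM}, start from automorphisms which are assumed to act on
configuration spaces. We assume nothing of this kind. The ingredients of our formula
for the obstructions are known: its genus $1$ term is the elliptic lift of
Enriquez \cite{E} and Hain--Matsumoto \cite{HM2}, and the handles are assembled as in
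\cite{AKKN}. Our main contribution is the converse, that nothing else normalizes the
Johnson image.

\section{Statement of the Result}

Let $H=H_g=H_1(\Sigma_{g,1};\qq)$, with a symplectic basis $\{a_i,b_i\}_{i=1}^g$,
$a_i\cdot b_j=\delta_{ij}$. Let $L=L(H)$ be the free Lie algebra, contained in the
tensor algebra $T=T(H)$. We put $\omega_i:=[a_i,b_i]$ and $\omega:=\sum_i\omega_i$.
The Lie algebra $\hh_g=\bigoplus_{k\geq1}\hh_g(k)$ consists of the derivations of $L$
which kill $\omega$ and raise the degree by $k\geq 1$. Let $\mm_g$ be the subalgebra
generated by $\hh_g(1)\cong\Lambda^3H$. Extension by zero gives
$\hh_g\subset\hh_{g+1}$, and the subscript $\infty$ indicates the union over all $g$.
We call
$$
\st_g:=\hh_g\cap\mm_\infty
$$
the {\it stable Johnson image}. Normalizers in $\hh_g$ are denoted by $N(\,\cdot\,)$.\par

We write derivations in terms of cyclic words, that is, elements of $|T|:=T/[T,T]$.
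The class of $u\in T$ is $|u|$. For a generator $X$, the cyclic derivative
$\pa_XF\in T$ of a cyclic word $F$ is the sum, over the occurrences of $X$,
of the remaining word read from the next letter on.
Let $\cT(H)$ be the span of the elements $|uv|$ with $u,v\in L$. Its elements are
called {\it trees}. A tree $F$ of length $k+2$ defines a derivation
$\sigma_F\in\hh_g(k)$ by $\sigma_F(a_i)=-\pa_{b_i}F$ and $\sigma_F(b_i)=\pa_{a_i}F$.
This identifies such trees with $\hh_g(k)$ for $k\geq1$, and with
$\mathfrak{sp}(H)$ for $k=0$ \cite{Ko}.\par

Let $\mathfrak{t}_r$ be the Drinfeld--Kohno Lie algebra on $r$ strands, with generators
$t_{ij}$. By Furusho's theorem \cite{Fu}, Drinfeld's Lie algebra
$\grt=\bigoplus_{n\geq3}\grt(n)$ \cite{D} consists in degree $n$ of the Lie polynomials
$\psi(X,Y)$ which satisfy
\begin{equation}\label{pent}
\begin{split}
&\psi(t_{12},t_{23})+\psi(t_{01}+t_{02},t_{13}+t_{23})+\psi(t_{01},t_{12})\\
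&\qquad=\psi(t_{02}+t_{12},t_{23})+\psi(t_{01},t_{12}+t_{13})
\end{split}
\end{equation}
in $\mathfrak{t}_4$. To $\psi\in\grt(n)$ we attach the tree
$$
F_\psi(X,Y):=\frac1{n+1}\bigl|X\psi(-X-Y,X)+Y\psi(-X-Y,Y)\bigr|.
$$
The two feet of the $i$-th handle are represented by the Lie series
$$
\aligned
x_i&:=\frac{\ad b_i}{e^{\ad b_i}-1}(a_i)
=a_i+\frac12\omega_i+\sum_{q=1}^\infty\frac{B_{2q}}{(2q)!}(\ad b_i)^{2q}(a_i),\\
y_i&:=-e^{\ad b_i}(x_i)=\omega_i-x_i,
\endaligned
$$
where the $B_{2q}$ are the Bernoulli numbers. We define $\xi_\psi\in\hh_g(2n)$ to be
the component of length $2n+2$ of the series
\begin{equation}\label{Xi}
\Xi_\psi:=\sum_{i=1}^gF_\psi(x_i,y_i)
+\sum_{i=2}^gF_\psi(\omega_1+\dots+\omega_{i-1},\omega_i),
\end{equation}
and extend $\psi\mapsto\xi_\psi$ linearly.

\begin{thm}\label{main}
Let $g\geq2$. For $\xi\in\hh_g$ the following conditions are equivalent.
\begin{enumerate}
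\item[{\rm(a)}] $[\xi,\hh_g(1)]\subset\st_g$.
\item[{\rm(b)}] $\xi\in N(\st_g)$.
\item[{\rm(c)}] $\xi-\xi_\psi\in\st_g$ for some $\psi\in\grt$.
\end{enumerate}
The element $\psi$ is unique, and $\xi\mapsto\psi$ induces an isomorphism of Lie
algebras $N(\st_g)/\st_g\cong\grt$.
\end{thm}

Now let $g\geq3$ and fix a prime $\ell$. The arithmetic fundamental group of the moduli
space over $\qq$ of genus $g$ curves with a non-zero tangent vector acts on the
pro-$\ell$ completion of $\pi_1(\Sigma_{g,1})$. The graded quotients of its Johnson
filtration span a Lie subalgebra $\mm_g^{\rm ar}\subset\hh_g\otimes\qq_\ell$, which
contains $\mm_g\otimes\qq_\ell$ as an ideal. The {\it Galois obstructions} are the
elements of the quotient. This quotient is the Galois Lie algebra of
$\mathbb{P}^1\setminus\{0,1,\infty\}$ \cite{N} \cite{Ma} \cite{Ta}, and it is free on one
generator in each of the degrees $6,10,14,\dots$ \cite{HM1} \cite{B}. See also \cite{H2}.

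\begin{thm}\label{galois}
If $k\geq1$ and $g\geq3k+3$, then
$$
N(\mm_g)(k)=\mm_g(k)\oplus\{\xi_\psi;\ \psi\in\grt(k/2)\},
\qquad N(\mm_g)(k)\otimes\qq_\ell=\mm_g^{\rm ar}(k).
$$
Here $\grt(k/2)$ is zero if $k$ is odd or less than $6$.
\end{thm}

\section{Preliminaries}

We add punctures to the surface. Let $Z=\{z_1,\dots,z_r\}$ be new letters of
degree $2$, and let $T(H;Z)$, $L(H;Z)$ and $\cT(H;Z)$ be the tensor algebra, the free
Lie algebra and the space of trees on $H$ and $Z$. The case $H=0$ is allowed.
The degree of a cyclic word is the sum of the degrees of its letters minus $2$.
We denote the antipode of $T(H;Z)$ by $\iota$, and extend $\ad$ multiplicatively from
the generators to $T(H;Z)$. Thus $|\ad(w)(u)\,v|=|u\,\ad(\iota w)(v)|$.\par

Following \cite{MT} and \cite{K}, we put $(uX)\mt(Yv):=u\,(X\mt Y)\,v$ for generators
$X$ and $Y$, where
$$
X\mt Y:=X\cdot Y\quad(X,Y\in H),\qquad z_i\mt z_j:=-\delta_{ij}z_i,
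$$
and the mixed values are zero. The element $-(\omega+\sum_iz_i)$ is a two-sided unit
for $\mt$. A cyclic word $F$ defines a derivation $\sigma_F$, given on $H$ as before
and by $\sigma_F(z_i)=[z_i,\pa_{z_i}F]$. It kills $\omega+\sum_iz_i$. The formula
\begin{equation}\label{br}
[F,G]:=\sigma_F(G)=\sum_{X,Y}\bigl|\pa_XF\;\ad(X\mt Y)(\pa_YG)\bigr|
\end{equation}
defines the graded Goldman bracket, and $\sigma$ is a homomorphism of Lie algebras
(see \cite{AKKN}). The cyclic derivatives of a tree are Lie polynomials, so that the
trees form a graded Lie subalgebra.\par

For $T=T(H;Z)$ and $L=L(H;Z)$ we have $[T,T]=[L,T]$. Hence the
Poincar\'e--Birkhoff--Witt theorem gives $|T|=\bigoplus_i|\mathrm{Sym}^iL|$, and the
trees are the summand $i=2$. The projection onto the trees commutes with all
homomorphisms and derivations of free Lie algebras.

\begin{lem}\label{subst}
Let $\varphi$ be a homomorphism between two such tensor algebras, possibly completed,
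which sends the generators to Lie series. If $\varphi(X)\mt\varphi(Y)=\varphi(X\mt Y)$
for all generators $X,Y$, then $\varphi$ preserves the bracket (\ref{br}).
\end{lem}
\begin{proof}
Write a Lie series as $s=\sum_Xs_XX$. Then $s=-\iota s=\sum_XX\,\iota(s_X)$, and any
derivation $\delta$ satisfies $\delta s=\sum_X\ad(s_X)(\delta X)$. The latter gives the
chain rule $\pa_X(\varphi F)=\sum_Y\ad(\iota((\varphi Y)_X))\,\varphi(\pa_YF)$. Therefore
$$
[\varphi F,\varphi G]=\sum_{Y,Y'}\bigl|\varphi(\pa_YF)\;
\ad(\varphi Y\mt\varphi Y')\,\varphi(\pa_{Y'}G)\bigr|=\varphi[F,G].\qedhere
$$
\end{proof}

In particular, punctures may be replaced by sums of $\omega_i$'s and $z_j$'s, possibly
empty, provided that the images of different generators involve disjoint handles and
punctures. The next lemma allows us to replace them by feet of handles, too.
As in \cite{K}, the proof reads off the pairing from the boundary.

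\begin{lem}\label{feet}
We have $x_i\mt x_i=-x_i$, $y_i\mt y_i=-y_i$ and $x_i\mt y_i=y_i\mt x_i=0$.
\end{lem}
\begin{proof}
Let $\varepsilon$ be the augmentation. The pairing
$\rho(u,v):=(u-\varepsilon(u))\mt(v-\varepsilon(v))$ satisfies
$$
\aligned
\rho(uu',v)&=u\rho(u',v)+\rho(u,v)\varepsilon(u'),\\
\rho(u,vv')&=\rho(u,v)v'+\varepsilon(v)\rho(u,v').
\endaligned
$$
Put $x=x_i$ and $\gamma=e^{b_i}$, so that $\omega_i=x-\gamma x\gamma^{-1}$. From
$1-\gamma=\rho(\omega_i,\gamma)=(1-\gamma)\rho(x,\gamma)$ we get $\rho(x,\gamma)=1$,
because the completed tensor algebra is a domain. Then
$$
-x=\rho(x,\omega_i)=\rho(x,x)(1-\gamma^{-1})-x\gamma^{-1},
$$
whence $\rho(x,x)=-x$. The other identities follow from $y_i=\omega_i-x_i$.
\end{proof}

Next we introduce the pushing map. Let $z$ be one more puncture. The {\it order} of a
cyclic word is the number of its letters $z$. The tree $|z^2|$ is central, and we
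disregard it in the target of the maps $P$ and $\beta(\xi)$ below. This changes nothing
in degrees other than $2$. Define a Lie homomorphism
$$
P:L(H;Z)\longrightarrow\cT(H;Z,z),\qquad P(X):=|Xz|\quad\text{for every generator }X.
$$
By induction on the length of $u$, the formula (\ref{br}) gives
\begin{equation}\label{lead}
P(u)=|uz|+(\text{terms of order}\geq2).
\end{equation}
In particular $P(\omega_i)=|\omega_iz|$. One may think of the higher terms as the
self-intersections of $u$. For $\xi\in\cT(H;Z)$ we put
$$
\beta(\xi)(u):=[\xi,P(u)]-P(\sigma_\xi u).
$$
The map $\beta(\xi)$ is a derivation along $P$, so it is determined by its values on the
generators. By (\ref{lead}) its values have order $\geq2$. Since $\beta(\xi)=\xi\cdot P$
for the natural action of $\cT(H;Z)$ on linear maps, we have
\begin{equation}\label{coc}
\beta([\xi,\xi'])=\xi\cdot\beta(\xi')-\xi'\cdot\beta(\xi).
\end{equation}
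Thus $\operatorname{Ker}\beta$ is a Lie subalgebra. It contains $\hh_g(1)$, because a
tree of degree $2$ and order $\geq2$ is a multiple of $|z^2|$.\par

Put $R=T(H;Z)$. Cutting at the letters $z$ identifies the cyclic words of order $j\geq1$
with the $\mathbb{Z}/j$-coinvariants of $R^{\otimes j}$, which form a direct summand of
$R^{\otimes j}$. Let $u\cdot G$ denote the diagonal action of $\ad u$ on
$R^{\otimes j}$. Inner derivations act trivially on cyclic words. So, for $G$ of order $j$,
\begin{equation}\label{act}
[P(u),G]=u\cdot G+(\text{terms of order}>j).
\end{equation}

\begin{lem}\label{cent}
{\rm(1)} If $X$ is one of the free generators of a tensor algebra $R$, then the kernel
of $\ad X$ on $R^{\otimes j}$ is $\qq[X]^{\otimes j}$.\par
{\rm(2)} Let $G$ be a tree of degree $\geq3$, all of whose terms contain $z$. If $G$
commutes with $P(v)$ and $P(w)$ for linearly independent $v,w\in H$, then $G=0$.
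\end{lem}
\begin{proof}
Write $R=\qq[X]\oplus R'$, where $R'$ is spanned by the words containing another letter.
The operator $\ad X$ is injective on $R'$, so the graded module $R'$ is free over
$\qq[\ad X]$. The tensor product of a free module with any module is free.
This proves (1). In (2), the lowest order part of $G$ is a multiple of some $|z^j|$,
by (\ref{act}) and (1). Here $j\geq3$, and then $|z^j|$ is not a tree.
\end{proof}

Theorems \ref{main} and \ref{galois} are consequences of the following, where $Z=\emptyset$.

\begin{thm}\label{eq}
Let $g\geq2$.
\begin{enumerate}
\item[{\rm(i)}] $\st_g=\{\xi\in\hh_g;\ \beta(\xi)=0\}$. Moreover $\st_g(k)=\mm_g(k)$ if
$g\geq3k$.
\item[{\rm(ii)}] For $\psi\in\grt$ and $u\in L(H)$ we have
$$
[\xi_\psi+F_\psi(\omega,z),P(u)]=P(\sigma_{\xi_\psi}u).
$$
\item[{\rm(iii)}] If $\xi\in\hh_g$ and $\beta([\eta,\xi])=0$ for all $\eta\in\hh_g(1)$,
then $\beta(\xi)=\beta(\xi_\psi)$ for a unique $\psi\in\grt$.
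\end{enumerate}
\end{thm}

We shall use three results from the literature. For a tree $F(X,Y)$ we abbreviate
$F(z_0+z_1,z_2)$ to $F^{01,2}$, and so on.

\begin{thm}[Drinfeld \cite{D}, Alekseev--Torossian \cite{AT}]\label{at}
The assignment $t_{ij}\mapsto|z_iz_j|$ embeds $\mathfrak{t}_r$ into the Lie algebra of
trees in $r$ punctures. The map $\psi\mapsto F=F_\psi$ is an injective Lie homomorphism,
and we have $\pa_XF=\psi(-X-Y,X)$, $\pa_YF=\psi(-X-Y,Y)$ and
\begin{equation}\label{dF}
F^{1,2}-F^{01,2}+F^{0,12}-F^{0,1}=\psi(t_{01},t_{12}).
\end{equation}
\end{thm}

Since $\psi(X,Y)=-\psi(Y,X)$, a comparison of the derivatives $\pa_X$ shows that
\begin{equation}\label{sym}
F_\psi(X,Y)=F_\psi(Y,X)=F_\psi(-X-Y,Y).
\end{equation}

Let $C_g(k)$ be the weight $k$ part of the graph complex $\mathsf{GC}_{(g),1}$ of
\cite{FNW} for surfaces. It is spanned by connected graphs without tadpoles, having $v$
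vertices, $e$ edges and $d\geq0$ hairs labelled by $H_g$, with $2e-2v+d=k$. All vertices
are at least trivalent, hairs included, and the cohomological degree is $2v-e-d+1$.
The differential splits a vertex or joins two hairs.

\begin{thm}[\cite{FNW}, \cite{KRW}, \cite{W1}]\label{gc}
Fix $k\geq3$. For all large $g$, the cohomology of $C_g(k)$ is concentrated in degree $0$,
and there is an $\Sp(H_g)$-equivariant surjection $H^0(C_g(k))\to\mm_g(k)$, compatible
with increasing $g$, whose kernel is a trivial representation. The subcomplex of graphs
without hairs has no cohomology in degrees less than $3$.
\end{thm}

Indeed, Felder, Naef and Willwacher identify the stable cohomology with the graded
Torelli Lie algebra in these weights, and the assertion on the kernel is due to Kupers and
Randal-Williams. The graphs without hairs form Kontsevich's complex $\mathsf{GC}_2$ with
degrees raised by $3$, and Willwacher proved $H^{<0}(\mathsf{GC}_2)=0$.\par

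A representation of $\Sp_\infty=\bigcup_g\Sp(H_g)$ is {\it algebraic} if it is a
subquotient of a finite sum of tensor powers of $H_\infty$. The following is stated over
$\mathbb{C}$, which suffices for our linear assertions.

\begin{thm}[Sam--Snowden {\cite[\S4]{SS}}]\label{ss}
The modules $H_\infty^{\otimes d}$, $d\geq0$, are injective among the algebraic
representations, and have no non-zero invariants if $d>0$. The higher derived functors of
$M\mapsto M^{\Sp(H_g^\perp)}$ vanish on every subquotient of $H_\infty^{\otimes d}$ with
$d\leq g$.
\end{thm}

Let us deduce Theorem \ref{main} from Theorem \ref{eq}. Clearly (b) implies (a).
By (i) and (iii), (a) implies (c) with a unique $\psi$. An element $\delta\in\st_g$
commutes with $P$ and with $F_\psi(\omega,z)$, so $\delta\cdot\beta(\xi_\psi)=0$ by (ii).
Then (\ref{coc}) gives $[\delta,\xi_\psi]\in\st_g$, and (c) implies (b). Since $\hh_g$
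commutes with all trees in $\omega$ and $z$, the commutator of two instances of (ii)
shows that $[\xi_\psi,\xi_{\psi'}]$ corresponds to $[F_\psi,F_{\psi'}]$. So
$\xi\mapsto\psi$ is a Lie homomorphism.\par

Suppose $g\geq3k+3$. By (i), $\st_g$ and $\mm_g$ agree in degrees $k$ and $k+1$. As
$\mm_g$ is generated by $\hh_g(1)$, an element of $\hh_g(k)$ normalizes $\mm_g$ if and
only if it satisfies (a). This gives the first equality of Theorem \ref{galois}. Next,
$\mm_g^{\rm ar}(k)\subset N(\mm_g)(k)\otimes\qq_\ell$. The Lie algebra $\grt$ is free on
one generator in each odd degree $\geq3$ \cite{O} \cite{W2} \cite{EnS}. Hence both spaces
have the same dimension, and the second equality follows.

\section{Proof of the Result}

It remains to prove Theorem \ref{eq}. We begin with (i). Put
$\mathfrak{g}:=\mathfrak{sp}(H_\infty)\oplus\mm_\infty\subset\cT(H_\infty)$.

\begin{lem}\label{even}
Let $a,b,v\in H_\infty$ satisfy $a\cdot b=1$ and $v\cdot a=v\cdot b=0$. Then
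$|v\,(\ad b)^n(a)|\in\mathfrak{g}$ for $n=1$ and for every even $n\geq0$.
\end{lem}
\begin{proof}
All trees of length $2$ or $3$ lie in $\mathfrak{g}$. More generally, so does any tree
whose letters lie in an isotropic subspace. Indeed, a monomial of length $\geq4$ can be
written as $|uu'|$ with $u$ and $u'$ of length $\geq2$. Choose $c,d$ orthogonal to all its
letters with $c\cdot d=1$. Then $|uu'|=[|uc|,|u'd|]$, and induction applies.\par

Let $n\geq2$ be even. Choose symplectic pairs $(c,d)$ and $(c',d')$ orthogonal to each
other and to $a,b,v$. For a word $W$ in $b$ and $v$, put $Q(W):=|d\,\ad(W)(c)|$ and
$Q'(W):=|d'\ad(W)(c')|$. We have
$$
Q(WW')-Q'(W'W)=\bigl[\,|d\,\ad(W)(c')|,\ |d'\ad(W')(c)|\,\bigr]\in\mathfrak{g}.
$$
Hence $Q(W)\equiv Q'(W)$ modulo $\mathfrak{g}$, and this class is invariant under
rotations of $W$. The symplectic map $c\mapsto d$, $d\mapsto-c$ preserves $\mathfrak{g}$,
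fixes $Q'(W)$, and sends $Q(W)$ to $-Q(\iota W)$. If $W=b^pvb^q$ has length $n$, then
$\iota W=b^qvb^p$ is a rotation of $W$. So $Q(W)\in\mathfrak{g}$ for these words.
Finally the element $[\,|da|,|c\,(\ad b)^n(v)|\,]$ of $\mathfrak{g}$ equals
$-|a\,(\ad b)^n(v)|$ plus trees in which one $b$ has been replaced by $d$. The latter are
linear combinations of the $Q(b^pvb^q)$ with $p+q=n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eq} {\rm(i)}]
For $\xi\in\hh_g$ the condition $\beta(\xi)=0$ is unchanged when the genus is increased,
since $\beta(\xi)$ vanishes on $H_g^\perp$. As $\operatorname{Ker}\beta$ is a subalgebra
containing all elements of degree $1$, it contains $\st_g$.\par

Conversely, let $\xi\in\hh_g(k)$ satisfy $\beta(\xi)=0$. We may assume $k\geq3$, since
$\mm_\infty$ and $\hh_\infty$ agree in degrees $1$ and $2$ \cite{H1}. Let $v\in H_g$ and
$u=\sigma_\xi(v)$. Then $P(u)=|uz|$. Choose a symplectic pair $(a,b)$ in $H_g^\perp$, and
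replace $z$ by the foot $x=\frac{\ad b}{e^{\ad b}-1}(a)$. By Lemmas \ref{subst} and
\ref{feet}, $|ux|$ is a Lie polynomial in the series $|wx|$, $w\in H_g$. The odd Bernoulli
numbers beyond the first vanish, so all components of these series lie in $\mathfrak{g}$
by Lemma \ref{even}. Taking the lowest component of $|ux|$, we obtain
$$
[\xi,|va|]=|ua|\in\mm_\infty.
$$
Also $\xi$ commutes with $\mathfrak{sp}(H_g^\perp)$. This subalgebra and the elements
$|va|$ generate $\mathfrak{sp}(H_\infty)$. Therefore the class of $\xi$ in
$\hh_\infty(k)/\mm_\infty(k)$ is $\Sp_\infty$-invariant.\par

By Theorems \ref{gc} and \ref{ss}, $C:=\bigcup_gC_g(k)$ is a bounded complex of injective
algebraic representations whose only cohomology is $H^0(C)$. Its invariants are the graphs
without hairs. Hence
$$
\operatorname{Ext}^1(\qq,H^0(C))=H^1(C^{\Sp_\infty})=0.
$$
The kernel of $H^0(C)\to\mm_\infty(k)$ is a trivial representation, hence injective. So
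$\mm_\infty(k)$ is a direct summand of $H^0(C)$, and
$\operatorname{Ext}^1(\qq,\mm_\infty(k))=0$. If $\xi\notin\mm_\infty$, then
$\mm_\infty(k)+\qq\xi$ would contain a non-zero invariant. This is impossible, because
$\hh_\infty(k)$ embeds in $H_\infty^{\otimes(k+2)}$. Thus $\xi\in\st_g$.\par

The iterated bracket $(\Lambda^3H_\infty)^{\otimes k}\to\mm_\infty(k)$ is surjective, and
its kernel embeds in $H_\infty^{\otimes3k}$. If $g\geq3k$, it remains surjective on
$\Sp(H_g^\perp)$-invariants by Theorem \ref{ss}. This means $\mm_g(k)=\st_g(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eq} {\rm(ii)}]
We work in the degree completions. Let $\psi\in\grt(n)$, and put $F=F_\psi$,
$\widetilde\Xi=\Xi_\psi+F(\omega,z)$ and $\mathfrak{p}=P(\widehat L(H))$. Fix $i$, write
$a,b,x,y$ for $a_i,b_i,x_i,y_i$, and put $D=\ad b$. The derivation $\sigma_{P(b)}$ sends
$a$ to $-z$ and $z$ to $-Dz$, and kills the other generators. By induction,
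$$
P(D^qa)=|(D^qa)z|-|(D^{q-1}z)z|\qquad(q\geq1).
$$
The last term vanishes for even $q$ and is $|z^2|$ for $q=1$. Hence $P(x)=|xz|$, and so
$P(y)=|yz|$.\par

For the moment, regard the $2g$ feet and $z$ as independent punctures. To an ordering and
complete bracketing of their sum, attach the sum of $F(s,s')$ over all the brackets
$(s+s')$ which occur. By (\ref{dF}) and (\ref{sym}), any two such elements differ by an
element of $\mathfrak{t}_{2g+1}$. If the two bracketings agree after $z$ is deleted, the
difference vanishes at $z=0$. Then it is a Lie polynomial in the $|x_jz|$ and $|y_jz|$.
Now substitute the Lie series for the feet, using Lemmas \ref{subst} and \ref{feet}.
The series $\widetilde\Xi$ comes from a bracketing in which $z$ is added last.
Moving $z$ next to $x$ or $y$, we obtain
$$
\widetilde\Xi\equiv K_x\equiv K_y\pmod{\mathfrak{p}},\qquad
K_s:=\Xi_\psi\big|_{s\mapsto s+z}+F(s,z).
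$$
Here $\omega_j$ in (\ref{Xi}) is read as $x_j+y_j$. The element $K_x$ commutes with
$|xz|=P(x)$. So $[P(x),\widetilde\Xi]\in\mathfrak{p}$.\par

The automorphism $E:=\exp\sigma_{P(b)}$ satisfies $E(z)=e^{-D}z$ and
$E(a)=a-\frac{1-e^{-D}}{D}z$. Therefore
$$
E(x)=x-e^{-D}z,\qquad E(x+z)=x,\qquad E(y)=y+z.
$$
Conjugating by $e^b$ and using (\ref{sym}), we find $E(F(x,z))=F(-y-z,z)=F(y,z)$.
Thus $E(K_x)=K_y$, and $(e^{\ad P(b)}-1)\widetilde\Xi\in\mathfrak{p}$. Applying the
series $\ad P(b)/(e^{\ad P(b)}-1)$, we get $[P(b),\widetilde\Xi]\in\mathfrak{p}$.\par

The $x_i$ and $b_i$ generate $\widehat L(H)$ topologically. Hence
$[\widetilde\Xi,P(u)]-P(\sigma_{\Xi_\psi}u)$ lies in $\mathfrak{p}$ for every $u$. It has
order $\geq2$, since $F(X,Y)$ has no terms with fewer than two letters $Y$. By
(\ref{lead}) it vanishes. The component which raises the degree by $2n$ is the required
identity.
\end{proof}

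For (iii) we need a lemma on cocycles. For $v\in H$, the derivation
$$
\eta_v(w):=(v\cdot w)\omega-[v,w]\qquad(w\in H)
$$
kills $\omega$, so $\eta_v\in\hh_g(1)$. It acts on $R=T(H;Z)$, killing the letters in $Z$,
and diagonally on $R^{\otimes j}$.

\begin{lem}\label{cocycle}
Let $g\geq2$, and let $c:L(H)\to R^{\otimes j}$ be a homogeneous linear map with
$c([u,u'])=u\cdot c(u')-u'\cdot c(u)$. Suppose that $c$ commutes with every $\eta_v$, and
that $c(H)$ has positive degree. Then $c(u)=u\cdot f$ for some
$f\in\qq\langle\omega,Z\rangle^{\otimes j}$.
\end{lem}
\begin{proof}
The rewriting rule $a_1b_1\to\omega+b_1a_1-\sum_{i\geq2}[a_i,b_i]$ has no overlaps. So the
words in $a_i$, $b_i$, $\omega$ and $Z$ which avoid $a_1b_1$ form a basis of $R$. Filter
$R$ by the powers of the ideal generated by $\omega$ and $Z$. The associated graded
algebra is the free product of $\qq\langle\omega,Z\rangle$ and the Hopf algebra
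$U:=T(H)/(\omega)$. Thus $M_p:=\operatorname{gr}^p(R^{\otimes j})$ is a sum of copies of
$U^{\otimes(j+p)}$. We note two facts.\par

First, $\eta_v$ acts on $M_p$ by $-\ad v$ on each factor $U$. The words avoiding $a_1b_1$
are stable under multiplication by $a_2$ and $b_2$ on both sides. So Lemma \ref{cent} (1),
applied to $a_2$ and $b_2$, shows that the common kernel of the $\eta_v$ on $M_p$ lies in
$\qq\langle\omega,Z\rangle^{\otimes j}$.\par

Second, for $p\geq1$, the action $u\cdot(\ )$ makes $M_p$ a free $U$-module. Indeed, in
each summand some factor $R$ contains $\omega$ or a letter of $Z$, and $u$ acts on the
first copy of $U$ in that factor by left multiplication. The summand is therefore the
tensor product of the regular module with another module. In particular $b_1$ acts
injectively on $M_p$.\par

Suppose $c$ takes values in the $p$-th step of the filtration, and let
$\bar c:L(H)\to M_p$ be its leading part. The element
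$$
\bar c(\omega)=\sum_i\bigl(a_i\cdot\bar c(b_i)-b_i\cdot\bar c(a_i)\bigr)
$$
is killed by all $\eta_v$, while each of its terms has positive degree in the factors $U$.
So $\bar c(\omega)=0$.\par

If $p=0$, the equation $\bar c(\eta_vw)=\eta_v\bar c(w)$ reduces to $w\cdot\bar c(v)=0$
for all $v,w\in H$. Hence $\bar c(v)$ is a constant, and it is zero by the assumption on
the degree.\par

Let $p\geq1$. Any relation $\sum_i(a_iq_i-b_ir_i)=0$ in $U$ has the form $r_i=a_if$,
$q_i=b_if$. To see this, lift it to an element of $(\omega)=\omega T(H)+H(\omega)$ and
compare first letters. Since $M_p$ is free, $\bar c(\omega)=0$ thus gives
$\bar c(u)=u\cdot f$ for some $f\in M_p$. As $\bar c$ commutes with $\eta_v$, we have
$u\cdot\eta_vf=0$ for all $u$. So $\eta_vf=0$, and
$f\in\qq\langle\omega,Z\rangle^{\otimes j}$. Regard $f$ as an element of $R^{\otimes j}$.
It is killed by the $\eta_v$ there as well. Hence $u\mapsto c(u)-u\cdot f$ satisfies the
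same assumptions as $c$, and takes values in the next step of the filtration. The
filtration is finite in each degree, so the procedure terminates.
\end{proof}

\begin{lem}\label{corr}
Let $g\geq2$, and let $\xi\in\cT(H;Z)$ have degree $k\geq3$. Suppose that
$\beta([\eta,\xi])=0$ for all $\eta\in\hh_g(1)$. Then there is a unique tree $G$ in the
letters $\omega$, $Z$ and $z$, of degree $k$ and order $\geq2$, such that
$$
[\xi+G,P(u)]=P(\sigma_\xi u)\qquad\text{for all }u\in L(H).
$$
\end{lem}
\begin{proof}
Uniqueness follows from Lemma \ref{cent} (2). By (\ref{coc}), $\beta(\xi)$ commutes with
$\hh_g(1)$. So does the map $u\mapsto\beta(\xi)(u)+[G,P(u)]$ on $L(H)$, for any tree $G$
in $\omega$, $Z$ and $z$. We start from $G=0$. Suppose this map has values of order
$\geq j\geq2$, and let $c$ be its part of order $j$. By (\ref{act}), $c$ is a cocycle with
values in $R^{\otimes j}$. Its values on $H$ have positive degree in $R$, because a tree
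in $z$ alone has degree $2$. Apply Lemma \ref{cocycle}, and project to cyclic words and
then to trees. We obtain $c(u)=u\cdot f$ with a tree $f$ of order $j$ in $\omega$, $Z$ and
$z$. Replacing $G$ by $G+f$ removes the part of order $j$. For reasons of degree, the map
vanishes on $H$ after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eq} {\rm(iii)}]
We may assume that $\xi$ is homogeneous of degree $k\geq3$. Lemma \ref{corr} with
$Z=\emptyset$ gives a unique tree $F(X,Y)$ such that
\begin{equation}\label{one}
[\xi+F(\omega,z),P(u)]=P(\sigma_\xi u)\qquad(u\in L(H)).
\end{equation}
In view of (ii), it suffices to show that $F=F_\psi$ for some $\psi\in\grt$. If $k$ is odd,
then $F=0$. So let $k=2n$. Then $F$ has length $n+1$. A tree of length $3$ in two letters
vanishes, so we may assume $n\geq3$.\par

We use two punctures $z_1,z_2$, and write $P_1$ and $P_2$ for the corresponding pushing
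maps on $L(H)$ and $L(H;z_1)$. From now on $\beta$ refers to $P_2$. Put
$\xi_1:=\xi+F(\omega,z_1)$. For $\eta\in\hh_g(1)$ we have $[\eta,\xi_1]=[\eta,\xi]$, and
$\beta([\eta,\xi])$ vanishes on $H$ and on $z_1$. Lemma \ref{corr} with $Z=\{z_1\}$ gives
a tree $G(\omega,z_1,z_2)$ such that
$$
c(u):=\beta(\xi_1)(u)+[G,P_2(u)]
$$
vanishes for $u\in H$. We claim that $c(z_1)=0$ and $G=F(\omega+z_1,z_2)$.\par

Let $v\in H$. The tree $P_1(v)$ acts by $w\mapsto(v\cdot w)z_1$ and $z_1\mapsto[z_1,v]$.
The identities
$$
[P_1(v),|wz_2|]=(v\cdot w)|z_1z_2|,\qquad
[P_1(v),|z_1z_2|]=[\,|z_1z_2|,|vz_2|\,]
$$
show that $\beta(P_1(v))=0$. So $\beta$ vanishes on $P_1(L(H))$, which contains
$[P_1(v),\xi_1]$ by (\ref{one}). By (\ref{coc}), $\beta(\xi_1)$ commutes with $P_1(v)$.
Evaluated at $w\in H$, this says
$$
\bigl[[P_1(v),G],P_2(w)\bigr]=-(v\cdot w)\,c(z_1).
$$
Letting $w$ run over $v^\perp$, we get $[P_1(v),G]=0$ from Lemma \ref{cent} (2). Then
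$c(z_1)=0$.\par

Write $z_0$ for the first argument of $G$. Since $\sigma_{P_1(v)}$ kills $\omega+z_1$,
$$
0=[P_1(v),G]=\bigl|\,v\,[\pa_{z_1}G-\pa_{z_0}G,\ z_1]\,\bigr|\quad\text{at }z_0=\omega.
$$
Take $v=b_1$. The elements $b_1$ and $\omega$ generate a free subalgebra of $T(H)$, so
the substitution $z_0=\omega$ is injective on the cyclic words in $b_1,z_0,z_1,z_2$ which
contain $z_1$ or $z_2$. Hence the Lie polynomial $\pa_{z_1}G-\pa_{z_0}G$ of length $n$
commutes with $z_1$, and is zero. It follows that $G(z_0+sz_1,(1-s)z_1,z_2)$ does not
depend on the scalar $s$. So $G=G(z_0+z_1,0,z_2)$. Setting $z_1=0$ in $c|_H=0$, we see
from the uniqueness of $F$ that $G(z_0,0,z_2)=F(z_0,z_2)$. This proves the claim.\par

Put $f:=\pa_YF$. Then $\sigma_{\xi_1}(z_1)=[z_1,f(\omega,z_1)]$, and $\xi$ commutes with
$|z_1z_2|$. Thus $c(z_1)=0$ is the image, under $z_0\mapsto\omega$, of the genus $0$
identity
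$$
[F^{0,1}+F^{01,2},t_{12}]=[t_{12},f(t_{02},t_{12})].
$$
The tree $t_{12}$ kills $z_0$, and acts on $z_1$ and $z_2$ by $-\ad(z_1+z_2)$. So it
commutes with $F^{1,2}$ and $F^{0,12}$, and hence with
$$
W:=F^{1,2}-F^{01,2}+F^{0,12}-F^{0,1}-f(t_{02},t_{12}).
$$
Cut the cyclic words at the letters $z_0$, and apply Lemma \ref{cent} (1) to $z_1+z_2$.
We find $W=W_1(z_0,z_1+z_2)+W_2(z_1,z_2)$, where every term of $W_1$ contains $z_0$. By its
definition, $W$ vanishes both at $z_0=0$ and at $z_2=0$. The first gives $W_2=0$, and the
second gives $W_1=0$.\par

The element $t_{01}+t_{02}+t_{12}$ is central in $\mathfrak{t}_3$. Hence $W=0$ is the
equation (\ref{dF}) for $\psi(X,Y):=f(-X-Y,Y)$. Its left-hand side $\Phi$ is a coboundary,
so that
$$
\Phi^{1,2,3}-\Phi^{01,2,3}+\Phi^{0,12,3}-\Phi^{0,1,23}+\Phi^{0,1,2}=0.
$$
By Lemma \ref{subst} and the embedding of $\mathfrak{t}_4$ in Theorem \ref{at}, this is
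the pentagon equation (\ref{pent}). Therefore $\psi\in\grt(n)$. The trees $F$ and $F_\psi$
have the same derivative $\pa_Y$, and all their terms contain $Y$. So $F=F_\psi$, and the
proof of Theorem \ref{eq} is finished.
\end{proof}

\end{document}
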